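\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Id}{Id}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Maximum volume sections of the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $k$-dimensional sections of largest volume of the $n$-dimensional cube. The largest volume was known if $k$ divides $n$, if $n\leq 2k$, and if $k=2$. We determine it for all $n$ and $k$, together with all extremal subspaces. In particular, we prove the conjecture, stated by Ivanov and Tsiutsiurupa, that every central section of maximal volume is an affine cube.
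\end{abstract}

\maketitle

\section{Introduction}

How small and how large a $k$-dimensional central section of the $n$-dimensional unit cube can be is a classical question of convex geometry. Its first half has a simple answer: no section has smaller volume than a $k$-face. This was shown for hyperplanes by Hadwiger \cite{H72} and by Hensley \cite{H79}, and in general by Vaaler \cite{V79}. For the history of the subject and related problems, see the surveys \cite{NT23} and \cite{Z05}.

The second half is harder. In 1986, Ball \cite{B86} proved that the largest hyperplane section has volume $\sqrt2$. Three years later \cite{B89} he showed that the volume of a $k$-dimensional section is at most
\begin{equation}\label{eq:ball}
\min\left\{ (n/k)^{k/2},\ 2^{(n-k)/2}\right\}.
\end{equation}
This is attained if $k$ divides $n$, and if $n\leq 2k$. For the remaining pairs, Ivanov and Tsiutsiurupa \cite{IT21} stated the conjecture that every maximal section is an affine cube. If $n=mk+r$ with $0\leq r<k$, this predicts the maximum
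\begin{equation}\label{eq:conj}
m^{(k-r)/2}(m+1)^{r/2}.
\end{equation}
They found necessary conditions for maximality and settled the case $k=2$. As far as we know, no case with $k\geq3$, $n>2k$ and $k\nmid n$ has been solved, the first one being $k=3$, $n=7$.

The purpose of this paper is to prove the conjecture for all $n$ and $k$. Our use of optimality is in the spirit of the work of G.Horv\'ath and L\'angi \cite{GL16}, which builds on \cite{BH70}, on maximum volume polytopes with few vertices inscribed in a sphere. They compare an optimal configuration with its simple modifications, read the resulting conditions on the multiple points of a Gale diagram, and obtain a splitting into orthogonal parts of almost equal size. Here the normal vectors of the section play the role of the Gale diagram (cf. Remark~\ref{rem:gale}).

In Section~\ref{sec:prelim} we show that two normal vectors of an optimal section either agree up to sign or enclose an angle that is not too small. In Section~\ref{sec:estimate} we improve the first bound in (\ref{eq:ball}) by a term depending on these angles. In Section~\ref{sec:large} we combine the two results and solve the problem for $n\geq 2k$. Section~\ref{sec:small} adds the equality case for $n<2k$, where the maximum is due to Ball. Section~\ref{sec:remarks} contains an application and some questions.

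We write $|x|$ for the Euclidean norm, $o$ for the origin, $\vol_k$ for $k$-dimensional volume, and $u\otimes u$ for the matrix $uu^T$. Inequalities between symmetric matrices are meant in the positive semidefinite sense. We set $C^n=[-\frac12,\frac12]^n$. A $k$-dimensional linear subspace of $\R^n$ is \emph{balanced} if it is spanned by $k$ vectors with entries in $\{-1,0,1\}$ whose supports partition $\{1,\ldots,n\}$ into sets of sizes $\lfloor n/k\rfloor$ or $\lceil n/k\rceil$. Such a subspace meets $C^n$ in a rectangular box of volume (\ref{eq:conj}).

\section{Preliminaries}\label{sec:prelim}

By a \emph{system} we mean a finite sequence $U=(u_1,\ldots,u_n)$ of vectors spanning $\R^k$. Let
\[
Q(U)=\{x\in\R^k: |\langle u_i,x\rangle|\leq 1 \mbox{ for all } i\},
\]
\[
V(U)=2^{-k}\vol_k(Q(U))\,\det\Big(\sum_i u_i\otimes u_i\Big)^{1/2}.
\]
The value $V(U)$ does not change if we apply an invertible linear map to $U$, or change the sign of a vector. Thus we may assume that $\sum_i u_i\otimes u_i=\Id$, and then we call $U$ \emph{normalized}. In this case $x\mapsto(\langle u_i,x\rangle)_{i=1}^n$ is an isometry of $\R^k$ onto a subspace $H$ of $\R^n$, and $V(U)=\vol_k(C^n\cap H)$. Every $k$-dimensional subspace arises in this way.

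For a normalized system of nonzero vectors, we set
\[
\sigma_i=|u_i|^2,\qquad z_{ij}=1-\frac{\langle u_i,u_j\rangle^2}{\sigma_i\sigma_j},\qquad \mu_i=\#\{j: z_{ij}=0\}.
\]
So $\mu_i$ counts the vectors parallel to $u_i$, including $u_i$ itself. We have $\sum_i\sigma_i=k$ and $\sum_j\langle u_i,u_j\rangle^2=\sigma_i$. We also set
\begin{equation}\label{eq:w}
w_i=\frac1{\sigma_i}\sum_{j:\,z_{ij}>0}\langle u_i,u_j\rangle^2=1-\sum_{j:\,z_{ij}=0}\sigma_j .
\end{equation}

The next notion takes the place of Property Z in \cite{BH70} and \cite{GL16}. It is important that it lets us change the number of vectors.

\begin{defi}
Let $m$ be a positive integer. For a system $U$ of $n$ vectors in $\R^k$, let
\[
R_m(U)=V(U)\,m^{-k/2}\left(1+\frac1m\right)^{-(n-mk)/2}.
\]
A normalized system is \emph{$m$-optimal} if it maximizes $R_m$ among all systems in $\R^k$, with any number of vertices.
\end{defi}

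For fixed $n$, the maximum of $V$ is attained by the compactness of the Grassmannian. By (\ref{eq:ball}), $R_m$ tends to zero uniformly as $n\to\infty$. Hence $m$-optimal systems exist. They satisfy $R_m(U)\geq1$, since $m$ copies of a basis give the value $1$.

The reformulation above, and the idea of replacing one vector by a copy of another one, can be found in \cite{IT21}.

\begin{lemma}\label{lem:basic}
Let $U$ be $m$-optimal, let $X$ be uniformly distributed in $Q(U)$, and let $\rho=m^{-1/2}(1+\frac1m)^{m/2}$. Then
\begin{enumerate}
\item[(\ref{lem:basic}.1)] $\frac1{m+1}\leq\sigma_i\leq\frac1m$ for every $i$;
\item[(\ref{lem:basic}.2)] $|\sigma_i-\sigma_j|\leq\sigma_i\sigma_jz_{ij}$ for every $i,j$; in particular, parallel vectors of $U$ agree up to sign, and $w_i=1-\mu_i\sigma_i$;
\item[(\ref{lem:basic}.3)] for every $v\neq o$, the density of $\langle v,X\rangle$ at $0$ is at most $\rho/(2|v|)$.
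\end{enumerate}
\end{lemma}

\begin{proof}
Adding a copy of $u_i$ does not change $Q(U)$ and multiplies the determinant by $1+\sigma_i$. Thus $1+\sigma_i\leq1+\frac1m$. If $\sigma_i<1$, then deleting $u_i$ does not decrease $Q(U)$ and multiplies the determinant by $1-\sigma_i$. Thus $(1-\sigma_i)(1+\frac1m)\leq1$. This proves (\ref{lem:basic}.1).

Replacing $u_j$ by a copy of $u_i$ does not decrease $Q(U)$ either. Hence
\[
1\geq\det(\Id+u_i\otimes u_i-u_j\otimes u_j)=1+\sigma_i-\sigma_j-\sigma_i\sigma_jz_{ij},
\]
which gives (\ref{lem:basic}.2).

Finally, adding $m$ copies of $v/\eps$, we obtain
\[
\Prob(|\langle v,X\rangle|\leq\eps)\sqrt{1+m|v|^2/\eps^2}\leq\left(1+\frac1m\right)^{m/2}.
\]
The density of $\langle v,X\rangle$ is even and log-concave, so it is continuous at $0$. Letting $\eps\to0$ yields (\ref{lem:basic}.3).
\end{proof}

The next lemma is proved by merging almost parallel vectors.

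\begin{lemma}\label{lem:sep}
Let $m\geq2$ and let $U$ be $m$-optimal. If $\mu_i\leq m-1$ and $0<z_{ij}\leq0.32$, then
\[
z_{ij}\geq 7.5\,\mu_i\left(1+\frac1m\right)^{-m-1}\frac{\sigma_i^{3/2}}{\sqrt{m+1}} .
\]
\end{lemma}

\begin{proof}
Write $\mu=\mu_i$, $N=\mu+1$, $z=z_{ij}$ and $s=\sqrt{\sigma_i\sigma_j}$. After changing signs, we may assume that $U$ contains $\mu$ copies of $u_i$ and that $\langle u_i,u_j\rangle=s\sqrt{1-z}$. Set
\[
v=\frac{\mu u_i+u_j}{N},\qquad h=u_i-u_j,\qquad \nu=N|v|^2,\qquad \eta=\frac{\mu}{N}|h|^2 .
\]
The parallelogram spanned by $v$ and $h$ has area $s\sqrt z$, and
\begin{equation}\label{eq:merge}
\mu\, u_i\otimes u_i+u_j\otimes u_j=N\,v\otimes v+\frac\mu N\,h\otimes h .
\end{equation}
The left-hand side is at most $\Id$, so $\nu\leq1$. By (\ref{lem:basic}.2) and $s\leq\frac1m\leq\frac12$,
\begin{equation}\label{eq:h}
|h|^2=\frac{(\sigma_i-\sigma_j)^2}{(\sqrt{\sigma_i}+\sqrt{\sigma_j})^2}+\frac{2sz}{1+\sqrt{1-z}}
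\leq sz\left(\frac{s^2z}4+\frac2{1+\sqrt{1-z}}\right)\leq1.117\,sz .
\end{equation}
Since $\mu s/N\leq(m-1)/m^2\leq\frac14$, this implies $\eta<0.09$.

Let $X$ be uniform in $Q(U)$, and let $f$ be the even, log-concave density of $(\langle v,X\rangle,\langle h,X\rangle)$. For $x\neq0$, the function $t\mapsto f(t,ty/x)$ is even and does not increase in $|t|$. Its integral is the density of $\langle h-\frac yxv,X\rangle$ at $0$. As $|h-\frac yxv|\geq s\sqrt z/|v|$, we obtain from (\ref{lem:basic}.3) that
\[
2|x|f(x,y)\leq\frac{\rho|v|}{2s\sqrt z}.
\]
Since $u_i=v+\frac1Nh$ and $u_j=v-\frac\mu Nh$, the density vanishes for $x>1$. For $0<x\leq1$ it vanishes unless $y$ lies in a fixed interval of length $N^2(1-x)/\mu$. Hence, for every $\eps>0$,
\begin{equation}\label{eq:tip}
\Prob\left(|\langle v,X\rangle|>e^{-\eps}\right)\leq K\int_{e^{-\eps}}^1\frac{1-x}x\,dx\leq\frac{K\eps^2}2,
\quad\mbox{where } K=\frac{N^2\rho|v|}{2\mu s\sqrt z}.
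\end{equation}

Now replace $u_j$ and the $\mu$ copies of $u_i$ by $N$ copies of $e^\eps v$. The new polytope contains all points of $Q(U)$ with $|\langle v,x\rangle|\leq e^{-\eps}$. By (\ref{eq:merge}) and $\nu\leq1$, the new determinant is
\begin{align*}
\det\left(\Id-\frac\mu Nh\otimes h+(e^{2\eps}-1)N\,v\otimes v\right)&\geq(1-\eta)\left(1+(e^{2\eps}-1)\nu\right)\\
&\geq(1-\eta)e^{2\nu\eps}.
\end{align*}
Choose $b=\min\{\nu^2/K,\frac16\}$ and $\eps=b/\nu$. Then $K\eps^2\leq b$, so (\ref{eq:tip}) and optimality give
\[
\frac1{1-\eta}\geq\left(1-\frac b2\right)^2e^{2b}\geq\left(1-\frac b2\right)^2(1+2b+2b^2)\geq1+b+\frac{b^2}4(1-6b)\geq1+b .
\]
Thus $b\leq\eta/(1-\eta)<\frac16$, and therefore
\[
\frac{\mu|h|^2}{N(1-\eta)}\geq\frac{\nu^2}K=\frac{2\mu|v|^3s\sqrt z}{\rho}\geq\frac{2\mu s^4z^2}{\rho|h|^3},
\]
where we used $|v||h|\geq s\sqrt z$. Together with (\ref{eq:h}) and $N^2\geq4\mu$, this yields
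\[
z\geq\frac{4N^2s^3}{\rho^2}\cdot\frac{0.91^2}{1.117^5}\geq\frac{7.5\,\mu s^3}{\rho^2}.
\]
It remains to note that $s^2\geq\sigma_i/(m+1)$.
\end{proof}

\section{An estimate for arbitrary sections}\label{sec:estimate}

The first bound in (\ref{eq:ball}) follows from the inequality $V(U)\leq\prod_i\sigma_i^{-\sigma_i/2}$ of \cite{B89}, which is a case of the Brascamp--Lieb inequality. We improve it by keeping track of the losses in the transportation proof of Barthe \cite{Ba98}. One step in that proof is a determinant inequality of Ball and Barthe, for which we need a remainder term. A different remainder was used by B\"or\"oczky and Hug \cite{BH17} in their stability results. Let
\[
\chi(x)=|x|-1+e^{-|x|}.
\]

\begin{lemma}\label{lem:det}
If $U$ is normalized and $f_1,\ldots,f_n\in\R$, then
\[
\log\det\sum_ie^{f_i}u_i\otimes u_i\geq\sum_i\sigma_if_i+\sum_{i<j}\langle u_i,u_j\rangle^2\chi(f_i-f_j).
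\]
\end{lemma}

\begin{proof}
Let $F(t)=\log\det\sum_ie^{\min\{f_i,t\}}u_i\otimes u_i$. The matrix here equals $e^t(\Id-A_t)$, where
\[
A_t=\sum_{j:\,f_j<t}(1-e^{f_j-t})\,u_j\otimes u_j
\]
has its eigenvalues in $[0,1)$. As $(\Id-A_t)^{-1}\geq\Id+A_t$, for $t\notin\{f_1,\ldots,f_n\}$ we have
\[
F'(t)=\sum_{i:\,f_i>t}\langle u_i,(\Id-A_t)^{-1}u_i\rangle\geq\sum_{i:\,f_i>t}\sigma_i+\sum_{i,j:\,f_j<t<f_i}(1-e^{f_j-t})\langle u_i,u_j\rangle^2 .
\]
Now integrate from $\min f_i$ to $\max f_i$, using $F(\min f_i)=k\min f_i$.
\end{proof}

We also need the Gaussian transportation inequality of Talagrand.

\begin{theorem}[\cite{T96}]\label{thm:Tal}
Let $\gamma$ be the standard Gaussian density in $\R^k$, and let $Y$ be a random vector with density $g$ such that $D=\E\log(g(Y)/\gamma(Y))$ is finite. Then $Y$ can be coupled with a standard Gaussian vector $G$ so that $\E|Y-G|^2\leq2D$.
\end{theorem}

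From now on, let
\[
\kappa(w)=0.1-0.07w .
\]

\begin{theorem}\label{thm:deficit}
Every normalized system $U$ of nonzero vectors satisfies
\[
\log V(U)\leq-\frac12\sum_i\sigma_i\log\sigma_i-\sum_{i,j}\langle u_i,u_j\rangle^2z_{ij}\,\kappa(w_i).
\]
\end{theorem}

\begin{proof}
Set $\delta=-\frac12\sum_i\sigma_i\log\sigma_i-\log V(U)$. Let $T:(-1,1)\to\R$ be the increasing map carrying the uniform distribution to the standard Gaussian one, so that $T'=\sqrt{\pi/2}\,e^{T^2/2}$. On the interior of $Q(U)$, define
\[
\Theta(x)=\sum_i\sqrt{\sigma_i}\,T(\langle u_i,x\rangle)\,u_i .
\]
Let $X$ be uniform in $Q(U)$, and put
\[
Y=\Theta(X),\qquad \tau_i=T(\langle u_i,X\rangle),\qquad f_i=\tfrac12(\tau_i^2+\log\sigma_i).
\]
The derivative of $\Theta$ at $X$ is $\sqrt{\pi/2}\,\sum_ie^{f_i}u_i\otimes u_i$. It is positive definite, so $\Theta$ is a diffeomorphism onto its image. Since $\langle u_i,X\rangle$ has a bounded density, $\E\tau_i^2<\infty$, and all expectations below are finite. By the change of variables formula and Lemma~\ref{lem:det}, the quantity $D$ of Theorem~\ref{thm:Tal} satisfies
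\begin{align*}
D&=-\log V(U)-\E\log\det\sum_ie^{f_i}u_i\otimes u_i+\frac12\E|Y|^2\\
&\leq\delta-\E\sum_{i<j}\langle u_i,u_j\rangle^2\chi(f_i-f_j)-\frac12\E\Big(\sum_i\sigma_i\tau_i^2-|Y|^2\Big).
\end{align*}
Take $G$ as in Theorem~\ref{thm:Tal}, and set $G_i=\langle u_i,G\rangle/\sqrt{\sigma_i}$. Expanding the squares, we see that
\[
\sum_i\sigma_i(\tau_i-G_i)^2=\sum_i\sigma_i\tau_i^2-|Y|^2+|Y-G|^2 .
\]
Consequently,
\begin{equation}\label{eq:delta}
\delta\geq\E\sum_{i<j}\langle u_i,u_j\rangle^2\chi(f_i-f_j)+\frac12\E\sum_i\sigma_i(\tau_i-G_i)^2 .
\end{equation}

Next we eliminate the variables $\tau_i$. Let
\[
\Delta_{ij}=\tfrac12(G_i^2-G_j^2),\qquad S_{ij}=\tfrac12(G_i^2+G_j^2),\qquad p_{ij}=\tfrac35\Delta_{ij}e^{-S_{ij}/3}.
\]
Then $p_{ji}=-p_{ij}$, and $p_{ij}=0$ if $z_{ij}=0$. The pair $(G_i,G_j)$ is exchangeable, so $\E p_{ij}=0$. Moreover,
\begin{equation}\label{eq:p}
|p_{ij}|\leq\tfrac35S_{ij}e^{-S_{ij}/3}\leq\frac9{5e}<\frac23 .
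\end{equation}
For $|p|\leq\frac23$ we have
\[
\max_x\,(px-\chi(x))=|p|+(1-|p|)\log(1-|p|)=\sum_{l\geq2}\frac{|p|^l}{l(l-1)}\leq0.68p^2,
\]
where it is enough to check the last inequality at $|p|=\frac23$. We apply this in (\ref{eq:delta}) with $p=p_{ij}$. The terms containing $\log\sigma_i$ have mean zero. Writing $w_{ij}=\langle u_i,u_j\rangle^2/\sigma_i$ and $x_i=\sum_jw_{ij}p_{ij}$, we get
\[
\delta\geq\frac12\sum_i\sigma_i\,\E\Big(x_i\tau_i^2+(\tau_i-G_i)^2-0.68\sum_jw_{ij}p_{ij}^2\Big).
\]
Minimizing over $\tau_i$, and then using (\ref{eq:w}) and the concavity of $x/(1+x)$ for $x>-1$, we have
\[
x_i\tau_i^2+(\tau_i-G_i)^2\geq G_i^2\frac{x_i}{1+x_i}\geq\sum_jw_{ij}\frac{G_i^2p_{ij}}{1+w_ip_{ij}} .
\]
Thus it suffices to prove, omitting the indices of $p,\Delta,S,z$ and writing $w=w_i$, that
\begin{equation}\label{eq:pair}
\E\left(\frac{G_i^2p}{1+wp}-0.68p^2\right)\geq z\,(0.2-0.14w).
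\end{equation}

Since $G_i^2=S+\Delta$, exchanging $G_i$ and $G_j$ and averaging gives
\[
\E\frac{G_i^2p}{1+wp}=\E\frac{\Delta p-wSp^2}{1-w^2p^2}\geq\E(\Delta p-wSp^2).
\]
Here the numerator equals $\Delta p\,(1-\frac35wSe^{-S/3})$, which is nonnegative by (\ref{eq:p}). The variables $\xi_\pm=(G_i\pm G_j)/\sqrt2$ are independent centered Gaussians whose variances have sum $2$ and product $z$. Also $\Delta=\xi_+\xi_-$ and $S=\frac12(\xi_+^2+\xi_-^2)$. Hence, for $t>0$,
\[
\E\,\Delta^2e^{-tS}=\frac z{(1+2t+t^2z)^{3/2}},\qquad\E\,S\Delta^2e^{-tS}=\frac{3z(1+tz)}{(1+2t+t^2z)^{5/2}} .
\]
Using $t=\frac13$ and $t=\frac23$, we find that the left-hand side of (\ref{eq:pair}) is at least $z(\alpha(z)-w\beta(z))$, where
\[
\alpha(z)=\frac{16.2}{(15+z)^{3/2}}-\frac{6.6096}{(21+4z)^{3/2}},\qquad\beta(z)=\frac{87.48\,(3+2z)}{(21+4z)^{5/2}} .
\]
The function $\alpha$ decreases on $[0,1]$, because
\[
\left(\frac{21+4z}{15+z}\right)^{5/2}\geq1.4^{5/2}>\frac{4\cdot6.6096}{16.2}.
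\]
The function $\beta$ increases, because $\beta'(z)$ is a positive multiple of $1-z$. Finally, $\alpha(1)=0.2002482>0.2$ and $\beta(1)=0.139968<0.14$. This proves (\ref{eq:pair}).
\end{proof}

\section{Sections with $n\geq2k$}\label{sec:large}

In this section $m\geq2$. For $0\leq\varphi\leq1$, let
\[
\Lambda(\varphi)=\frac12\big(\log(m+\varphi)-(1-\varphi)\log m-\varphi\log(m+1)\big).
\]
This function measures how far Ball's estimate is from the conjectured one.

\begin{lemma}\label{lem:Lambda}
Let $a=m+\varphi$. Then
\begin{enumerate}
\item[(\ref{lem:Lambda}.1)] $a\Lambda(\varphi)\leq\lambda_m\varphi(1-\varphi)$, where $\lambda_2=0.109$, and $\lambda_m=0.076$ for $m\geq3$;
\item[(\ref{lem:Lambda}.2)] $a^2\Lambda(\varphi)\leq\frac1{15}$;
\item[(\ref{lem:Lambda}.3)] if $m=2$, then $\Lambda(\varphi)\leq0.0475\,\varphi(1-\varphi)$ and $\Lambda(\varphi)\leq0.0104$.
\end{enumerate}
\end{lemma}

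\begin{proof}
By partial fractions,
\[
\Lambda(\varphi)=\frac{\varphi(1-\varphi)}2I,\quad\mbox{where } I=\int_0^\infty\frac{dt}{(m+t)(m+1+t)(a+t)} .
\]
Since $a/(a+t)$ increases in $a$, we have $aI\leq(m+1)\log(1+\frac1m)-1$. This bound decreases in $m$, and equals $0.2163\ldots$ for $m=2$ and $0.1507\ldots$ for $m=3$. This proves (\ref{lem:Lambda}.1).

Let $g=(m(m+1)a)^{1/3}$. By H\"older's inequality the denominator in $I$ is at least $(g+t)^3$, so $I\leq1/(2g^2)$. Write $\varphi=\frac12+x$. Then $a\leq(m+\frac12)e^{2|x|/5}$ and $(m+\frac12)^2\leq e^{1/24}m(m+1)$. Therefore
\[
a^2\Lambda(\varphi)\leq\frac{1-4x^2}{16}\left(\frac{a^2}{m(m+1)}\right)^{2/3}\leq\frac1{16}e^{-4x^2+\frac{8|x|}{15}+\frac1{36}}\leq\frac1{16}e^{\frac4{225}+\frac1{36}}<\frac1{15}.
\]

For $m=2$, replacing $a$ by $2$ gives $I\leq\frac12-\log\frac32<0.095$. The concave function $\Lambda$ is maximal at $a=1/\log\frac32$, where its value is $0.01025\ldots$.
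\end{proof}

For an $m$-optimal system we set $\varphi_i=1/\sigma_i-m$, which lies in $[0,1]$ by (\ref{lem:basic}.1). If $w_i>0$, we also set $\ell_i=\Lambda(\varphi_i)/w_i$.

\begin{lemma}\label{lem:edge}
Let $U$ be $m$-optimal. If $u_i$ and $u_j$ are neither parallel nor orthogonal, then
\begin{equation}\label{eq:edge}
\ell_i+\ell_j<z_{ij}\big(\kappa(w_i)+\kappa(w_j)\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $z=z_{ij}>0$. By (\ref{eq:w}) we have $w_i,w_j>0$, and so $\mu_i,\mu_j\leq m$ by Lemma~\ref{lem:basic}. The matrix $\Id-\mu_iu_i\otimes u_i-\mu_ju_j\otimes u_j$ is positive semidefinite. Computing its determinant, we obtain
\begin{equation}\label{eq:psd}
1-z\leq\frac{w_i}{1-w_i}\cdot\frac{w_j}{1-w_j}.
\end{equation}
In the first three cases below we prove that
\begin{equation}\label{eq:half}
\ell_i<z\,\kappa(w_i),
\end{equation}
and we write $\sigma,\mu,w,\varphi$ for $\sigma_i,\mu_i,w_i,\varphi_i$.

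\emph{Case 1: $\mu\leq m-1$.} Here $\sigma\leq w\leq1-\sigma$. Suppose that (\ref{eq:half}) fails, that is,
\begin{equation}\label{eq:fail}
z\leq\frac{\Lambda(\varphi)}{w\kappa(w)}.
\end{equation}
Note that $w\kappa(w)$ is concave in $w$. If $m=2$, then $\frac12\leq w\leq\frac23$, so $w\kappa(w)\geq0.0325$, and $z\leq0.32$ by (\ref{lem:Lambda}.3). If $m\geq3$, then $w\kappa(w)\geq\min\{\sigma\kappa(\sigma),0.03\}$ and $\sigma\leq\frac13$, so $z<0.3$ by (\ref{lem:Lambda}.2). Thus Lemma~\ref{lem:sep} applies.

Since $1\leq\mu\leq\frac1\sigma-1$, we have $\mu w=\mu(1-\mu\sigma)\geq1-\sigma$. Also $\kappa(w)\geq\kappa(1-\sigma)$. Hence (\ref{eq:fail}) and (\ref{lem:Lambda}.2) give
\begin{equation}\label{eq:upper}
z\leq\frac{\mu\sigma^2}{15\psi(\sigma)},\quad\mbox{where }\psi(\sigma)=(1-\sigma)\kappa(1-\sigma)=0.03+0.04\sigma-0.07\sigma^2 .
\end{equation}
Let $m\geq3$. Then $\psi(\sigma)\geq0.03(1+\frac\sigma2)$. Furthermore, $(1+\frac1m)^{-m-1}\geq(\frac34)^4$ and $\sqrt{(m+1)\sigma}\leq\sqrt{1+\sigma}\leq1+\frac\sigma2$. So Lemma~\ref{lem:sep} and (\ref{eq:upper}) yield
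\[
\frac{2.37\,\mu\sigma^2}{1+\sigma/2}\leq z\leq\frac{2.23\,\mu\sigma^2}{1+\sigma/2},
\]
a contradiction. Let $m=2$. Then $\mu=1$, and Lemma~\ref{lem:sep} gives $z\geq1.28\,\sigma^{3/2}$. As $z\leq0.32$, it follows that $\frac13\leq\sigma<0.4$, and thus $\psi(\sigma)\geq0.0348$. Now (\ref{eq:upper}) gives $z\leq1.92\,\sigma^2\leq1.22\,\sigma^{3/2}$, again a contradiction.

\emph{Case 2: $\mu=m\geq3$.} Here $w=\varphi/(m+\varphi)\leq\frac14$ and $w/(1-w)=\varphi/m$. Since $1-w_j\geq\frac1{m+1}$, inequality (\ref{eq:psd}) gives $z\geq1-\varphi$. By (\ref{lem:Lambda}.1),
\[
\ell_i\leq0.076\,(1-\varphi)<0.0825\,z\leq z\kappa(w).
\]

\emph{Case 3: $m=2$ and $\mu_i=\mu_j=2$.} Here $w=\varphi/(2+\varphi)\leq\frac\varphi2$, and (\ref{eq:psd}) gives $z\geq1-\frac\varphi4$. Hence $z\kappa(w)\geq0.1-0.06\varphi$. By (\ref{lem:Lambda}.3), $\ell_i\leq0.0475(2+\varphi)(1-\varphi)$. Thus
\[
z\kappa(w)-\ell_i\geq0.005-0.0125\varphi+0.0475\varphi^2>0 .
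\]

Adding (\ref{eq:half}) to the same inequality for $j$ proves (\ref{eq:edge}), except, up to symmetry, in the following case.

\emph{Case 4: $m=2$, $\mu_i=2$ and $\mu_j=1$.} Here $w_i=\varphi_i/(2+\varphi_i)$ and $w_j=(1+\varphi_j)/(2+\varphi_j)$, so (\ref{eq:psd}) reads
\[
z\geq(1-\varphi_i)+\varphi_i\frac{1-\varphi_j}2 .
\]
By (\ref{lem:Lambda}.1), we have $\ell_i\leq0.109(1-\varphi_i)$ and $\ell_j\leq0.109\,\frac{\varphi_j(1-\varphi_j)}{1+\varphi_j}$. The last fraction is at most $3-2\sqrt2<0.172$, and also at most $\frac{1-\varphi_j}2$. Averaging these two bounds with weights $1-\varphi_i$ and $\varphi_i$, we obtain
\[
\ell_i+\ell_j\leq0.109\left(1.172(1-\varphi_i)+\varphi_i\frac{1-\varphi_j}2\right)\leq0.128\,z .
\]
On the other hand, $w_i+w_j\leq1$, and so $\kappa(w_i)+\kappa(w_j)\geq0.13$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm:large}
Let $n=mk+r$, where $m\geq2$ and $0\leq r<k$. Then every $k$-dimensional linear subspace $H$ of $\R^n$ satisfies
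\[
\vol_k(C^n\cap H)\leq m^{(k-r)/2}(m+1)^{r/2},
\]
with equality if and only if $H$ is balanced.
\end{theorem}

\begin{proof}
Let $U$ be any $m$-optimal system in $\R^k$, with $n'$ vectors, say. Since $\sum_i\sigma_i=k$ and $\sum_i\sigma_i\varphi_i=n'-mk$, Theorem~\ref{thm:deficit} gives
\[
0\leq\log R_m(U)\leq\sum_i\sigma_i\Lambda(\varphi_i)-\sum_{i,j}\langle u_i,u_j\rangle^2z_{ij}\,\kappa(w_i).
\]
If $w_i=0$, then $1/\sigma_i=\mu_i$ is an integer, and $\Lambda(\varphi_i)=0$. If $w_i>0$, then (\ref{eq:w}) shows that $\sigma_i\Lambda(\varphi_i)=\ell_i\sum_{j:\,z_{ij}>0}\langle u_i,u_j\rangle^2$. Therefore
\[
0\leq\log R_m(U)\leq\sum\langle u_i,u_j\rangle^2\Big(\ell_i+\ell_j-z_{ij}\big(\kappa(w_i)+\kappa(w_j)\big)\Big),
\]
where the sum runs over the pairs $i<j$ for which $u_i$ and $u_j$ are neither parallel nor orthogonal. By Lemma~\ref{lem:edge} every term is negative. Hence there are no such pairs, and $R_m(U)=1$.

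Thus the vectors of $U$ lie on $k$ mutually orthogonal lines, and $w_i=0$ for every $i$. By Lemma~\ref{lem:basic}, the vectors on one line agree up to sign, and their number $1/\sigma_i$ is $m$ or $m+1$. In other words, the subspace of $\R^{n'}$ belonging to $U$ is balanced.

We have shown that the maximum of $R_m$ is $1$. Applied to the normalized system of $H$, this is the required inequality. If equality holds, then this system is $m$-optimal, and so $H$ is balanced. The converse was noted in the Introduction.
\end{proof}

\section{Sections with $n<2k$}\label{sec:small}

In this range we only have to find the equality case in Ball's bound. We follow his argument, which uses the following two results.

\begin{theorem}[\cite{B86},\cite{B89}]\label{thm:Ball}\leavevmode
\begin{itemize}
\item[(i)] If $\theta_i$ are unit vectors and $c_i>0$ satisfy $\sum_ic_i\theta_i\otimes\theta_i=\Id$, then for all integrable $f_i:\R\to[0,\infty)$,
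\[
\int\prod_if_i(\langle\theta_i,x\rangle)^{c_i}\,dx\leq\prod_i\Big(\int_\R f_i\Big)^{c_i}.
\]
\item[(ii)] For $p\geq2$ we have $\int_\R\left|\frac{\sin\pi t}{\pi t}\right|^pdt\leq\sqrt{2/p}$, with equality only if $p=2$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:small}
If $k\leq n<2k$, then a $k$-dimensional linear subspace $H$ satisfies $\vol_k(C^n\cap H)=2^{(n-k)/2}$ if and only if it is balanced.
\end{theorem}

\begin{proof}
Assume that equality holds, and let $U$ be the normalized system of $H$. By (\ref{eq:ball}) it is $1$-optimal, so $\frac12\leq\sigma_i\leq1$ by (\ref{lem:basic}.1). A vector with $\sigma_i=1$ is orthogonal to all the others. Removing it and passing to its orthogonal complement changes neither $V(U)$ nor $n-k$. If this removes all vectors, then $H=\R^n$. Otherwise we keep the notation for the remaining system, in which $\frac12\leq\sigma_i<1$.

Let $g_i$ be the orthogonal projection of the $i$th coordinate vector onto $H^\perp$. Then $c_i=|g_i|^2=1-\sigma_i$ lies in $(0,\frac12]$, and $\sum_ig_i\otimes g_i$ is the identity of $H^\perp$. The number $V(U)$ is the density at $o$ of the projection onto $H^\perp$ of a uniform point of $C^n$. By Fourier inversion and Theorem~\ref{thm:Ball},
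\begin{align*}
V(U)&\leq\int_{H^\perp}\prod_i\left|\frac{\sin\pi\langle g_i,x\rangle}{\pi\langle g_i,x\rangle}\right|dx\\
&\leq\prod_i\left(\frac1{\sqrt{c_i}}\int_\R\left|\frac{\sin\pi t}{\pi t}\right|^{1/c_i}dt\right)^{c_i}\leq2^{(n-k)/2}.
\end{align*}
Equality forces $c_i=\frac12$ for every $i$. So the remaining system has $n=2k$ and $V(U)=2^{k/2}$, and by Theorem~\ref{thm:large} it consists of mutually orthogonal pairs of vectors, equal up to sign. Restoring the removed vectors, we see that the original subspace is balanced. The converse is clear.
\end{proof}

Combining (\ref{eq:ball}) with Theorems~\ref{thm:large} and~\ref{thm:small}, we obtain the conjecture.

\begin{corollary}\label{cor:main}
For all $1\leq k\leq n$, the largest volume of a $k$-dimensional central section of $C^n$ is given by (\ref{eq:conj}), and it is attained exactly at the balanced subspaces. In particular, every maximal section is a rectangular box.
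\end{corollary}

\section{Remarks and open problems}\label{sec:remarks}

First we explain how the extremal subspaces are related to the polytopes in \cite{GL16}.

\begin{remark}\label{rem:gale}
The subspace $H$ is the space of linear dependences of the vectors $g_1,\ldots,g_n$ defined in Section~\ref{sec:small}. So its normalized system is a linear Gale transform of these vectors. For $n\geq2k$, Theorem~\ref{thm:large} says that $C^n\cap H$ is maximal exactly if, up to signs, the $g_i$ are the vertices of $k$ regular simplices centered at $o$, lying in mutually orthogonal subspaces, with dimensions differing by at most one.
\end{remark}

\begin{remark}
Let $\xi\in\R^n$ have independent coordinates with densities $f_i\leq1$. Livshyts, Paouris and Pivovarov \cite{LPP16} proved by rearrangement that the density of any $(n-k)$-dimensional marginal of $\xi$ is bounded by (\ref{eq:ball}). Corollary~\ref{cor:main} shows that the best constant is (\ref{eq:conj}).

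Indeed, the marginal density at $y\in H^\perp$ is $\int_{\R^k}\prod_if_i(y_i+\langle u_i,x\rangle)\,dx$. Factors with $u_i=o$ are at most $1$. By the inequality of Brascamp, Lieb and Luttinger \cite{BLL74}, the integral does not decrease if every other factor $f_i(y_i+\cdot)$ is replaced by its symmetric decreasing rearrangement. After this, by Brunn's theorem, each factor is integrated against an even function that does not increase on $[0,\infty)$. So we may replace the factors, one by one, by the indicator of $[-\frac12,\frac12]$ without decreasing the integral. The result is $V(U)$.
\end{remark}

Our proof uses global optimality, and says little about sections that are only close to maximal.

\begin{problem}
Find a sharp stability version of Corollary~\ref{cor:main}, in terms of the distance of $H$ from the nearest balanced subspace.
\end{problem}

The largest complex hyperplane sections of the polydisc were found by Oleszkiewicz and Pe\l czy\'nski \cite{OP00}. We have not examined whether our method carries over to this setting.

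\begin{problem}
Does the analogue of Corollary~\ref{cor:main} hold for complex $k$-dimensional sections of the polydisc in $\mathbb{C}^n$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{B86} K. Ball, \emph{Cube slicing in $\R^n$}, Proc. Amer. Math. Soc. \textbf{97} (1986), 465--473.

\bibitem{B89} K. Ball, \emph{Volumes of sections of cubes and related problems}, in: Geometric Aspects of Functional Analysis (1987--88), Lecture Notes in Math. \textbf{1376}, Springer, 1989, 251--260.

\bibitem{Ba98} F. Barthe, \emph{On a reverse form of the Brascamp--Lieb inequality}, Invent. Math. \textbf{134} (1998), 335--361.

\bibitem{BH70} J. D. Berman and K. Hanes, \emph{Volumes of polyhedra inscribed in the unit sphere in $E^3$}, Math. Ann. \textbf{188} (1970), 78--84.

\bibitem{BH17} K. J. B\"or\"oczky and D. Hug, \emph{Isotropic measures and stronger forms of the reverse isoperimetric inequality}, Trans. Amer. Math. Soc. \textbf{369} (2017), 6987--7019.

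\bibitem{BLL74} H. J. Brascamp, E. H. Lieb and J. M. Luttinger, \emph{A general rearrangement inequality for multiple integrals}, J. Funct. Anal. \textbf{17} (1974), 227--237.

\bibitem{GL16} \'A. G.Horv\'ath and Z. L\'angi, \emph{Maximum volume polytopes inscribed in the unit sphere}, Monatsh. Math. \textbf{181} (2016), 341--354.

\bibitem{H72} H. Hadwiger, \emph{Gitterperiodische Punktmengen und Isoperimetrie}, Monatsh. Math. \textbf{76} (1972), 410--418.

\bibitem{H79} D. Hensley, \emph{Slicing the cube in $\R^n$ and probability}, Proc. Amer. Math. Soc. \textbf{73} (1979), 95--100.

\bibitem{IT21} G. Ivanov and I. Tsiutsiurupa, \emph{On the volume of sections of the cube}, Anal. Geom. Metr. Spaces \textbf{9} (2021), 1--18.

\bibitem{LPP16} G. Livshyts, G. Paouris and P. Pivovarov, \emph{On sharp bounds for marginal densities of product measures}, Israel J. Math. \textbf{216} (2016), 877--889.

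\bibitem{NT23} P. Nayar and T. Tkocz, \emph{Extremal sections and projections of certain convex bodies: a survey}, in: Harmonic Analysis and Convexity, De Gruyter, 2023, 343--390.

\bibitem{OP00} K. Oleszkiewicz and A. Pe\l czy\'nski, \emph{Polydisc slicing in $\mathbb{C}^n$}, Studia Math. \textbf{142} (2000), 281--294.

\bibitem{T96} M. Talagrand, \emph{Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. \textbf{6} (1996), 587--600.

\bibitem{V79} J. D. Vaaler, \emph{A geometric inequality with applications to linear forms}, Pacific J. Math. \textbf{83} (1979), 543--553.

\bibitem{Z05} C. Zong, \emph{What is known about unit cubes}, Bull. Amer. Math. Soc. \textbf{42} (2005), 181--211.

\end{thebibliography}

\end{document}
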